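# 2-Contraction with Periodic Inputs: Entrainment, Period Doubling, and Chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** A contractive system entrains to every periodic input. A 2-contractive system, whose flow shrinks areas rather than lengths, may instead respond with subharmonics or with chaos. We describe the steady states of a periodically forced 2-contractive system on a convex trapping region, in any dimension and for inputs of any size. First, periodic solutions accumulate on the support of every invariant measure. This is a closing lemma that involves no perturbation. Second, unless the system has a horseshoe, every ergodic measure is either periodic or an adding machine of period-doubling type. It follows that the system entrains globally if and only if it has a single periodic solution, and if and only if all its periodic solutions are locally asymptotically stable.

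The first two results were known for planar maps under an additional hypothesis on stable manifolds, called mild dissipation. Our key step shows that, for measures without atoms, 2-contraction implies this hypothesis in every dimension. We apply the results to the seasonally forced SEIR model.

**Keywords:** entrainment, compound matrices, subharmonics, closing lemma, stable manifolds, period doubling.

## 1. Introduction

Contraction theory describes completely how a system responds to a periodic input. If solutions evolve on a compact convex set and approach one another exponentially, then they all converge to one solution with the period of the input (Lohmiller and Slotine, 1998; Russo et al., 2010). Many models are not contractive, and this led Wu, Kanevskiy and Margaliot (2022) to study *$k$-contraction*, in which only $k$-dimensional volumes must decay.

For time-invariant systems, the case $k=2$ is well understood. Bounded solutions approach the equilibria, and a unique equilibrium is globally attracting (Smith, 1986a; Muldowney, 1990; Li and Muldowney, 1995b). The proof excludes closed orbits and then uses Pugh's closing lemma to exclude all other recurrence. Matveev and Pogromsky (2026) characterize $k$-contraction in this setting.

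Wu et al. end by asking what $k$-contraction implies when the vector field is periodic in time. The time-invariant argument fails here, because 2-contraction does not prevent a perturbation from creating periodic solutions of long period. Convergence theorems for periodic systems typically assume structure that excludes complicated dynamics, such as a cone condition (Smith, 1986b) or a sign pattern (Margaliot and Sontag, 2019), or they restrict the size of the input (Karafyllis and Krstic, 2026). Two examples show what can be expected in general.

**Example 1.** The Duffing oscillator $\dot x_1=x_2$, $\dot x_2=x_1-x_1^3-dx_2+u(t)$, with $d>0$, has divergence $-d$. It is therefore 2-contractive for every input. Depending on the periodic input, it has several periodic solutions, subharmonics, or a horseshoe (Guckenheimer and Holmes, 1983).

**Example 2.** In cylindrical coordinates, let $\dot r=r(1-r^2)$, $\dot\varphi=\omega$, $\dot z=-3z$. Regard this system as $T$-periodic, with $\omega T/2\pi$ irrational. It is 3-contractive, and the origin is the only solution whose period is a multiple of $T$. Yet almost every solution converges to an oscillation that is incommensurate with $T$.

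We show that a 2-contractive system on a convex trapping region never behaves as in Example 2. Every aperiodic steady state is accompanied by subharmonics of arbitrarily high order. In the absence of chaos, such a steady state must be of period-doubling type (Theorem 1). This yields a periodic counterpart of the Li–Muldowney theorem (Corollary 1).

The closest earlier work concerns area-contracting maps of the two-dimensional disc. Crovisier and Pujals (2018) call such a map strongly (now *mildly*) dissipative if the stable manifolds of typical points separate the disc. They verify this for Hénon maps with Jacobian of modulus below $1/4$, and prove that it implies our Theorem 1(a). Under the same hypothesis, Crovisier, Pujals and Tresser (2024) describe the maps of zero entropy in great detail, and their results contain our Theorem 1(b) for that class. In higher dimension, Katok (1980) approximates measures without zero Lyapunov exponents by periodic orbits, and Dujardin (2020) treats complex Hénon maps.

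We remove both the restriction to the plane and the hypothesis of mild dissipation. The main new step is that stable manifolds of non-atomic measures always separate (Theorem 2). Given this, our proof of Theorem 1(a) follows the one-dimensional argument of Crovisier and Pujals. The proof of Theorem 1(b) uses no planar topology. Its last step adapts ideas from the theory of tree maps (Blokh, 1994; Alsedà et al., 1997).

Section 2 collects the required tools. Section 3 states and proves the main results, and Section 4 gives applications.

## 2. Preliminaries

### 2.1 Periodic 2-contractive systems

Consider
$$\dot x=f(t,x),\qquad f(t+T,x)=f(t,x),\tag{1}$$
on an open set $X\subseteq\mathbb R^n$, $n\ge2$, where $f$ and its first two derivatives in $x$ are continuous. Let $P(a):=x(T,a)$ be the Poincaré map. A *periodic solution* is one whose period is a multiple of $T$, that is, a periodic point of $P$. Its *order* is its least period under $P$.

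The second multiplicative compound $A^{(2)}$ is the matrix of the $2\times2$ minors of $A$. Its Euclidean norm is $\sigma_1\sigma_2$, the product of the two largest singular values of $A$.

**Assumption 1.** There is a compact convex set $\Omega\subset X$ with $P(\Omega)\subset\operatorname{int}\Omega$, and there are $C,\eta>0$ such that
$$\|(DP^m(a))^{(2)}\|\le Ce^{-\eta m}\quad\text{for all }a\in\Omega,\ m\ge0.\tag{2}$$

Inequality (2) holds if (1) is 2-contractive in the sense of Wu et al. In particular, it holds if some matrix measure of the additive compound $J^{[2]}$ of the Jacobian is uniformly negative along solutions from $\Omega$. After cutting off $f$ away from these solutions, we may assume that $P$ is a compactly supported $C^2$ diffeomorphism of $\mathbb R^n$. The proofs use only the map $P$, so they also cover discrete-time systems.

**Remark 1.** Suppose that $X$ is convex, that $P$ has a compact attractor attracting all compact subsets of $X$, and that (2) holds on each compact subset. Then Assumption 1 holds with $T$ replaced by a multiple $NT$, and with $\Omega$ any compact convex neighborhood of the attractor in $X$. Theorem 1 and its corollaries pass from $P^N$ to $P$, since an ergodic measure of $P$ is an average of finitely many ergodic measures of $P^N$.

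The following estimate is essentially due to Douady and Oesterlé (1980). The Appendix contains a proof.

**Lemma 1.** There are $C_0,\kappa>0$ such that each $P^m(\Omega)$ is a finite union of sets whose diameters $d_i$ satisfy $\sum_i d_i^2\le C_0e^{-\kappa m}$.

### 2.2 Invariant measures and Lyapunov charts

By a *measure* we mean a $P$-invariant probability measure on $\Omega$. Each is carried by the compact set $\bigcap_mP^m(\Omega)\subset\operatorname{int}\Omega$, which $P$ maps onto itself.

Let $\nu$ be ergodic, with Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_n$. By (2), $\lambda_1+\lambda_2<0$. If $\lambda_1<0$, then $\nu$ is carried by an attracting periodic orbit (Barreira and Pesin, 2007). If $\lambda_1>0$ and $\nu$ has no atoms, then $P$ has a transverse homoclinic point, and hence a horseshoe (Katok, 1980). By the variational principle and Ruelle's inequality, $P$ thus has a horseshoe if and only if its topological entropy $h(P)$ on $\Omega$ is positive.

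Suppose now that $\nu$ has no atoms, so that $\lambda_1\ge0>\lambda_2$. Fix $0<c<\min\{|\lambda_2|/2,\kappa/4\}$ and put $\Gamma:=e^{\lambda_1+1}$. Give $\mathbb R\times\mathbb R^{n-1}$ the norm $\|(\tau,y)\|:=\max\{|\tau|,|y|\}$.

We use the standard Lyapunov charts (Ledrappier and Young, 1985; Barreira and Pesin, 2007), composed with the shear that flattens the local stable manifold. For every small $\delta>0$, they provide the following objects.

- An invariant set of full measure, whose points are called *regular*.
- A measurable function $\ell\ge1$ with $\ell(Pv)\le e^\delta\ell(v)$.
- For each regular $v$, global coordinates $z_v=(\tau_v,y_v)$ on $\mathbb R^n$, measurable in $v$, with $z_v(v)=0$ and
$$|w-w'|\le\|z_v(w)-z_v(w')\|\le\ell(v)|w-w'|.\tag{3}$$

The *chart box* $\{\|z_v\|\le1/\ell(v)\}$ lies in $\Omega$. On it, in the coordinates $z_v$ and $z_{Pv}$, the map $P$ has the form
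$$(\tau,y)\mapsto(\tau',y')=(\alpha\tau,Ay)+g(\tau,y).$$
Here $e^{\lambda_1-\delta}\le|\alpha|\le e^{\lambda_1+\delta}$ and $\|A\|\le e^{\lambda_2+\delta}$. The function $g$ is $\delta$-Lipschitz, $g(0)=0$, and the first component of $g$ vanishes when $\tau=0$.

We fix $\delta<c/6$ so small that the following consequences hold on every chart box.

- **(C1)** $|y'|\le e^{-c}\|(\tau,y)\|$ and $e^{-3\delta}|\tau|\le|\tau'|\le\Gamma|\tau|$. Moreover, $\tau'$ has the sign of $\alpha\tau$.
- **(C2)** If the difference of two points satisfies $|\Delta y|\le|\Delta\tau|$, then so does the difference of their images, and $\Delta\tau'$ has the sign of $\alpha\,\Delta\tau$.

The closed topological disc $W(v):=\{\tau_v=0,\ |y_v|\le1/\ell(v)\}$ is the local stable manifold. It satisfies $PW(v)\subset W(Pv)$ and $\operatorname{diam}P^mW(v)\to0$.

Since $\nu$ has no atoms, balls of radius $\varepsilon$ have uniformly small measure as $\varepsilon\to0$. Invariance and Fatou's lemma then give, for any integers $m_i\ge0$ and any points $w_i$,
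$$\nu\{v:|P^{m_i}v-w_i|\to0\}=0.\tag{4}$$
Call $w$ and $w'$ *asymptotic* if $|P^mw-P^mw'|\to0$. By (4), the points asymptotic to a given point form a null set.

### 2.3 Cuts and continua

Topological notions are relative to $\Omega$. A *cut* is a continuous function $\theta:\Omega\to[0,1]$ whose *transition set* $S:=\{0<\theta<1\}$ is nonempty and connected. A cut is constant on every connected set that misses $S$. The sets $\{\theta>0\}$ and $\{\theta<1\}$ are connected, because a component that missed $S$ would be open and closed in $\Omega$.

A *continuum* is a nonempty compact connected set.

**Lemma 2.** Let $\mathcal F$ be a nonempty family of continua in $\Omega$, and let $K\ge1$, $\varepsilon>0$. Suppose that each $C\in\mathcal F$ has an image $P^kC$, $0\le k\le K$, that contains two members of $\mathcal F$ at distance at least $\varepsilon$. Then $h(P)>0$.

*Proof.* Applying the hypothesis $N$ times gives $2^N$ points, any two of which are at least $\varepsilon$ apart at some time in $[0,NK]$. ∎

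## 3. Steady states of periodic 2-contractive systems

Assumption 1 is in force throughout.

**Theorem 1.** Let $\nu$ be an ergodic measure.

(a) The support of $\nu$ lies in the closure of the set of periodic points of $P$.

(b) Suppose that $h(P)=0$ and that $\nu$ is not carried by a periodic orbit. Then there is an integer $q\ge1$ such that
$$\lim_{k\to\infty}\ \sup_{j\in\mathbb Z}\,|P^{jq2^k}a-a|=0\quad\text{for almost every }a.\tag{5}$$
Moreover, $(P,\nu)$ is isomorphic to the adding machine $x\mapsto x+1$ on $\varprojlim\mathbb Z/(q'2^k)$, for some odd $q'$.

The steady states in (b) do occur for area-contracting maps (Gambaudo et al., 1989). Example 2 shows that both statements fail under 3-contraction. Its planar part is 2-contractive on an annulus around $r=1$, so some topological condition on $\Omega$ is also needed.

Both parts rest on the following result.

**Theorem 2.** Let $\nu$ be ergodic and without atoms. Almost every $u$ lies in a continuum $M(u)\subset\Omega$ with the following properties.

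(a) $M(u)$ coincides with $W(u)$ near $u$, and $P^kM(u)\subset W(P^ku)$ for all large $k$.

(b) $\Omega\setminus M(u)$ has exactly two components.

An ergodic measure with an atom is carried by a periodic orbit. For the rest of this section we therefore fix an ergodic measure $\nu$ without atoms.

### 3.1 Nested cuts

The idea is as follows. The set $P^m(\Omega)$ is so thin that it avoids the rim of a small disc parallel to $W(P^mv)$. The preimage of this disc then separates $\Omega$. The disc can be placed exponentially close to $W(P^mv)$, and this forces the preimages at consecutive times to be nested.

Put $r_m:=e^{-cm}$ and $H:=\Gamma e^{2c}$.

**Proposition 1.** Let $v$ be regular. There is an open box $B(v)=\{\|z_v\|<b\}$ inside the chart box, with $b>0$ depending only on $\lceil\ell(v)\rceil$, and for all large $m$ there are cuts $\theta_m^\pm$ with transition sets $S_m^\pm$, such that:

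(i) $\operatorname{dist}(v,S_m^\pm)\to0$, and $P^mS_m^\pm$ lies in $\{\|z_{P^mv}\|\le2Hr_m,\ \tau_{P^mv}\ne0\}$;

(ii) $\theta_{m+1}^\pm=1$ on $\{\theta_m^\pm>0\}$;

(iii) the open connected sets $R(v):=\bigcup_m\{\theta_m^+>0\}$ and $L(v):=\bigcup_m\{\theta_m^->0\}$ are disjoint, and they meet $B(v)$ exactly in $\{\tau_v>0\}$ and $\{\tau_v<0\}$, respectively.

We call $L(v)$ and $R(v)$ the *sides* of $v$.

*Proof.* Write $z_m=(\tau_m,y_m):=z_{P^mv}\circ P^m$. Change the signs of the $\tau_m$, $m\ge1$, so that $\alpha>0$ at each step. Since $\delta<c$ and $2c+2\delta<\kappa$, there is $m_0$ such that for all $m\ge m_0$,
$$2Hr_m\le1/\ell(P^mv),\qquad C_0\,\ell(P^mv)^2e^{-\kappa m}<(e^{c/2}-1)Hr_m^2.\tag{6}$$
Choose $b_0$ so that the points of $B_0:=\{\|z_0\|<b_0\}$ stay in the chart boxes up to time $m_0$ and satisfy $\|z_{m_0}\|\le Hr_{m_0}$. These constants, and $m_1$ below, can be chosen to depend only on $\lceil\ell(v)\rceil$.

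*Step 1: the local picture.* For $m\ge m_0$, let
$$Q_m:=\{w\in B_0:\|z_k(w)\|\le Hr_k\text{ for }m_0\le k\le m\}.$$
By (C1), $Q_{m+1}=\{w\in Q_m:|\tau_{m+1}(w)|\le Hr_{m+1}\}$. By (C2) and induction, $Q_m$ meets each segment $\{y_0=\text{const}\}$ of $B_0$ in an interval. On this interval $\tau_m$ and $\tau_{m+1}$ are strictly increasing, and they vanish where $\tau_0=0$.

On $Q_m$ we have $|\tau_0|\le e^{3\delta m}Hr_m$, which tends to zero. Choose $m_1>m_0$ so that this bound is below $b_0/2$ for $m\ge m_1$. For such $m$ the intervals are compact. At an endpoint, $|\tau_k|=Hr_k$ for some $k\le m$, and hence $|\tau_m|\ge e^{-3\delta(m-k)}Hr_k\ge Hr_m$. Thus $(y_0,\tau_m)$ is a proper continuous bijection, and so a homeomorphism, from $Q_m$ onto $\{|y|<b_0\}\times[-Hr_m,Hr_m]$.

*Step 2: the cuts.* Let $m\ge m_1$. By Lemma 1 and (3), the image of $\Omega$ under $(\tau_m,|y_m|)$ is a compact planar set of area at most $C_0\ell(P^mv)^2e^{-\kappa m}$. By (6), it misses some segment
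$$[t,t']\times\{s\}\subset(r_m,e^{c/2}r_m)\times(Hr_m,2Hr_m),\qquad t<t'.$$
So $\tau_m\in\{t,t'\}$ on the boundary of the open set $O:=\{w\in\Omega:t<\tau_m<t',\ |y_m|<s\}$. By Step 1, the set $Y_m:=Q_m\cap\{t<\tau_m<t'\}$ is connected and lies in $O$. Let $S_m^+$ be the component of $O$ that contains it.

The function equal to $(\tau_m-t)/(t'-t)$ on $S_m^+$, and to $0$ elsewhere, is continuous as a map $\Omega\to\mathbb R/\mathbb Z$. Since $\Omega$ is convex, it has a continuous lift $\theta_m^+:\Omega\to\mathbb R$. We choose the lift that equals $(\tau_m-t)/(t'-t)$ on $S_m^+$. Its range is an interval, and its values off $S_m^+$ are integers. So it is a cut with transition set $S_m^+$. By Step 1,
$$\theta_m^+=0\ \text{ on }Q_m\cap\{\tau_m\le r_m\},\qquad\theta_m^+=1\ \text{ on }Q_m\cap\{\tau_m\ge e^{c/2}r_m\}.\tag{7}$$
Define $\theta_m^-$ in the same way, using $-\tau_m$. Property (i) now holds.

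*Step 3: nesting.* On $S_m^+$, (C1) gives $\tau_{m+1}\ge e^{-3\delta}r_m>e^{c/2}r_{m+1}$. Hence $S_m^+$ and $S_{m+1}^+$ are disjoint.

On $Y_m$ we also have $\tau_{m+1}\le\Gamma e^{c/2}r_m\le Hr_{m+1}$. So $Y_m\subset Q_{m+1}$, and $\theta_{m+1}^+=1$ on $Y_m$ by (7). On $Y_{m+1}\subset Q_m$ we have $\tau_m\le e^{3\delta+c/2}r_{m+1}<r_m$, so $\theta_m^+=0$ there. By connectedness, $\theta_{m+1}^+=1$ on $S_m^+$ and $\theta_m^+=0$ on $S_{m+1}^+$. The connected set $\{\theta_m^+>0\}$ thus misses $S_{m+1}^+$ and contains $S_m^+$. This gives (ii).

Similarly, $S_m^+$ and $S_m^-$ are disjoint, $\theta_m^+=0$ on $S_m^-$, and $\theta_m^-=0$ on $S_m^+$. Hence $\theta_m^-=0$ on $\{\theta_m^+>0\}$, and $L(v)\cap R(v)=\emptyset$.

Finally, take $B(v)\subset Q_{m_1}$ and let $w\in B(v)$. If $\tau_0(w)=0$, then $w\in Q_m$ and $\tau_m(w)=0$ for all $m\ge m_1$, so $w$ lies in neither side. If $\tau_0(w)>0$, there is a last $m$ with $w\in Q_m$. For this $m$ we have $\tau_m(w)>Hr_{m+1}/\Gamma=e^cr_m$, so $w\in R(v)$ by (7). The case $\tau_0(w)<0$ is symmetric. ∎

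### 3.2 Ordering the stable manifolds

By Lusin's theorem, almost all regular points are covered by countably many disjoint compact sets $\Lambda$ of positive measure, called *blocks*, with the following properties.

- On $\Lambda$, the number $\lceil\ell(v)\rceil$ is constant, and $z_v|_\Omega$ depends continuously on $v$.
- $\Lambda\subset B(v)$ for every $v\in\Lambda$.
- There are points $b^\pm$ with $b^-\in L(v)$ and $b^+\in R(v)$ for every $v\in\Lambda$.

For $v,v'$ in one block, write $v<v'$ if $R(v)\cup L(v')=\Omega$. This implies $v'\in R(v)$, $v\in L(v')$, $R(v')\subset R(v)$ and $L(v)\subset L(v')$. So $<$ is a strict partial order.

**Lemma 3.**

(a) Two points of a block that are not asymptotic are comparable.

(b) For almost every $v\in\Lambda$, each neighborhood of $v$ contains a set of positive measure of points $v'<v$, and one of points $v'>v$.

(c) Each $w\in\Omega$ lies in $L(v)\cup R(v)$ for almost every $v$.

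*Proof.* (a) Since $v'\in B(v)\setminus W(v)$, the point $v'$ lies in a side of $v$. Likewise $v$ lies in a side of $v'$. Let $\theta_m,\theta_m'$ be the cuts defining these two sides, with transition sets $S_m,S_m'$.

By (i) and (ii), for all large $m$ we have $\theta_m=1$ somewhere on $S_m'$ and $\theta_m'=1$ somewhere on $S_m$. As $v,v'$ are not asymptotic, (i) gives arbitrarily large $m$ with $S_m\cap S_m'=\emptyset$. For such $m$, $\theta_m=1$ on all of $S_m'$ and $\theta_m'=1$ on all of $S_m$. The connected set $\{\theta_m<1\}$ then misses $S_m'$ and contains $S_m$, so $\theta_m'=1$ on it. Hence the two sides cover $\Omega$. Because of $b^\pm$, one is a left side and the other is a right side.

(b) For almost every pair in $\Lambda$, exactly one of $v<v'$ and $v'<v$ holds, according to the sign of $\tau_v(v')$. If (b) failed, there would be a subset of positive measure and small diameter in which almost no pair satisfies $v<v'$. This is impossible by symmetry.

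(c) Two points $v,v'$ of a block whose sides all miss $w$ are not comparable, so they are asymptotic. Now use (4). ∎

### 3.3 Stable manifolds separate

Write $w\sim w'$ if there are integers $m_i\to\infty$ and continua $C_i\subset\Omega$ such that
$$\operatorname{diam}P^{m_i}C_i\to0,\qquad\operatorname{dist}(w,C_i)\to0,\qquad\operatorname{dist}(w',C_i)\to0.$$
This relation does not depend on $\nu$. It is reflexive, symmetric and preserved by $P$, and it is closed by a diagonal argument. Define
$$M(u):=\{w\in\Omega:w\sim u\}.$$
Hausdorff limits of the $C_i$ are continua, so $M(u)$ is a continuum. It is upper semicontinuous in $u$, and $PM(u)\subset M(Pu)$. For regular $u$ it contains $W(u)$.

**Lemma 4.** For regular $v$, we have $\partial L(v)\cup\partial R(v)\subset M(v)$. For almost every $v$, the relations $v\sim w\sim w'$ and $w'\in B(v)$ imply $w'\in W(v)$.

*Proof.* Let $w\in\partial R(v)$. Then $\theta_m^+(w)=0$ for all $m$. On the other hand, every ball around $w$ contains a point where $\theta_m^+=1$ for all large $m$. Hence $\operatorname{dist}(w,S_m^+)\to0$, and $w\sim v$ by (i). The same argument applies to $\partial L(v)$.

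Next let $w_1\sim w_2$, with sequences $m_i$ and $C_i$. Suppose that $w_1,w_2$ lie in different sides of a regular point $v'$. For large $i$, the cut $\theta_{m_i}^+$ of $v'$ takes both values $0$ and $1$ on $C_i$. So $C_i$ meets its transition set, and $\operatorname{dist}(P^{m_i}v',P^{m_i}C_i)\to0$. By (4) and Lemma 3(c), $w_1$ and $w_2$ therefore lie in the same side of almost every $v'$.

Now let $v\in\Lambda$ satisfy Lemma 3(b), and let $v\sim w\sim w'$. Then $v$ and $w'$ lie in the same side of almost every $v'$. Suppose that $w'\in B(v)$ and $\tau_v(w')>0$. By continuity of the charts, $w'\in R(v')$ for all $v'\in\Lambda$ near $v$. But $v\in L(v')$ for a set of such $v'$ of positive measure, a contradiction. The case $\tau_v(w')<0$ is symmetric. ∎

*Proof of Theorem 2.* The main point is that $\operatorname{diam}P^kM(u)\to0$ for almost every $u$.

For each open ball $O$ with rational center and radius, let $U_O$ be the set of $u$ with $\operatorname{diam}P^k(\overline O\cap M(u))\to0$. It is Borel, since these diameters are upper semicontinuous in $u$. Put
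$$E:=\{(u,e):e\sim u\}\setminus\bigcup_O(U_O\times O).$$
This is a Borel set with compact fibers $E(u)$. It is forward invariant under $P\times P$: if a neighborhood of $Pe$ in $M(Pu)$ shrinks to a point under iteration, then so does a neighborhood of $e$ in $M(u)$.

Suppose that $E(u)\ne\emptyset$ on a set of positive measure. By ergodicity this holds almost everywhere. Choose $e(u)\in E(u)$ measurably. Let $\xi_N$ be the average of the first $N$ iterates of the distribution of $(u,e(u))$, and let $\xi$ be a weak limit of a subsequence. Then $\xi$ is invariant, has first marginal $\nu$, and is carried by the closed relation $\sim$. For every open $U\supset U_O$, along this subsequence,
$$\xi(U_O\times O)\le\xi(U\times O)\le\liminf\xi_N(U\times O)\le\nu(U\setminus U_O).$$
Hence $\xi(E)=1$. Passing to an ergodic component, we may assume that the second marginal $\nu'$ is ergodic. There are two cases.

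- If $\nu'$ has an atom $p$, then $p\sim u$ for a set of $u$ of positive measure. This set contains two non-asymptotic points $u,u'$ of one block, with $u$ as in Lemma 4. Then $u\sim p\sim u'$ and $u'\in B(u)\setminus W(u)$, a contradiction.
- If $\nu'$ has no atoms, apply Lemma 4 to $\nu'$. For $\xi$-almost every $(u,e)$, every $w\in M(u)$ satisfies $e\sim u\sim w$, so $M(u)\cap B(e)\subset W(e)$. Hence $(u,e)\notin E$, again a contradiction.

So $E(u)$ is empty for almost every $u$. The continuum $M(u)$ is then covered by finitely many relatively open sets, each of which shrinks to a point. Therefore $\operatorname{diam}P^kM(u)\to0$.

By Lemma 4, $M(v)\cap B(v)\subset W(v)$ for almost every $v$. The orbit of $u$ returns to a block infinitely often, and on a block the boxes $B(v)$ have uniform size. So $P^kM(u)\subset M(P^ku)\cap B(P^ku)\subset W(P^ku)$ for some $k$. This proves (a).

By (a) and (i), $M(u)$ misses $S_m^\pm$ for all large $m$. Since $\theta_m^\pm(u)=0$, it misses $L(u)\cup R(u)$. Lemma 3(c), applied to a countable dense set of points, shows that $L(u)\cup R(u)$ is dense in $\Omega$ for almost every $u$. By the first part of Lemma 4, we obtain the partition
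$$\Omega=L(u)\sqcup M(u)\sqcup R(u).$$
This proves (b). ∎

From now on we work in an invariant set of full measure, whose points are called *typical*. A typical point lies in a block and satisfies Lemma 3(b) and Theorem 2. It returns to its block, arbitrarily close to itself, under every power of $P$. Its orbit visits every relatively open subset of a block that has positive measure. Further null sets will be discarded as needed.

All points of $M(u)$ are asymptotic to $u$ when $u$ is typical. A recurrent point that is asymptotic to one of its own iterates is periodic. So distinct points of a typical orbit are not asymptotic, and their sets $M$ are disjoint.

For typical $x<y$, define the compact *slab* $Z(x,y):=\Omega\setminus(L(x)\cup R(y))$.

**Lemma 5.** Let $u\in\Lambda$ be typical, and let $V$ be an open neighborhood of $M(u)$. Then $R(u)\setminus V\subset R(v)$ and $L(u)\setminus V\subset L(v)$ for all typical $v\in\Lambda$ near $u$. In particular, $Z(x,y)\subset V$ for typical $x<u<y$ near $u$.

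*Proof.* The set $R(u)\setminus V$ is compact. Together with $b^+$, it lies in the closure of some $\{\theta_m^+>0\}$, which is a continuum in $R(u)$ by (ii). For $v$ near $u$, this continuum misses $M(v)$ by upper semicontinuity. It contains $b^+$, so it lies in $R(v)$. The other side is symmetric. ∎

### 3.4 Periodic solutions

*Proof of Theorem 1(a).* Let $u\in\Lambda$ be typical. Suppose that an open neighborhood $V$ of $M(u)$ contains no periodic point. By Lemmas 3 and 5, there is a set $\Lambda'\subset\Lambda$ of typical points, of positive measure, such that $Z(x,y)\subset V$ for all $x<y$ in $\Lambda'$. Shrinking $\Lambda'$, we find $k_0\ge1$ such that $P^kM(x)\subset W(P^kx)$ for all $x\in\Lambda'$ and $k\ge k_0$. The disc $W(P^kx)$ misses $M(x)$, so it lies in one side of $x$.

We claim that for $x<y$ in $\Lambda'$ and $k\ge k_0$,
$$P^kx\in R(x)\quad\Longrightarrow\quad P^ky\in R(y).\tag{8}$$
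Otherwise $W(P^kx)\subset R(x)$ and $W(P^ky)\subset L(y)$. Define a continuous map $F:\Omega\to\Omega$ as follows. On $Z(x,y)$, put $F=P^k$. By Tietze's theorem, extend $P^k|_{M(x)}$ to a map of $L(x)\cup M(x)$ into the disc $W(P^kx)$. Extend $P^k|_{M(y)}$ to a map of $M(y)\cup R(y)$ into $W(P^ky)$. Neither extension has a fixed point. By Brouwer's theorem, $P^k$ has a fixed point in $Z(x,y)\subset V$. This contradiction proves (8).

The open condition $\tau_x(y)>0$ holds for a set of pairs in $\Lambda'$ of positive measure. By ergodicity, there are therefore $x\in\Lambda'$ and $j\ge k_0$ such that $x':=P^jx\in\Lambda'$ and $x<x'$. In particular, $P^jx\in R(x)$. If $P^{ij}x\in R(x)$, then (8) gives
$$P^{(i+1)j}x=P^{ij}x'\in R(x')\subset R(x).$$
By induction, $P^{ij}x\in R(x')$ for all $i\ge2$. This is impossible, since $x$ lies in the open set $L(x')$ and is recurrent under $P^j$.

So some point of $M(u)$ lies in the closure of the periodic points. This closure is invariant, the point is asymptotic to $u$, and $u$ is recurrent. Hence $u$ lies in the closure too. ∎

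### 3.5 Period doubling

*Proof of Theorem 1(b).* Assume that $h(P)=0$, and fix a block $\Lambda$. A typical point $w$ *separates* two points if they lie in different sides of $w$.

*Step 1: a pseudometric.* For $x,y\in\Omega$, let $F_k(x,y)$ be the set of $v\in\Lambda$ such that $P^kC$ meets $M(v)$ for every continuum $C\subset\Omega$ containing $x$ and $y$. This condition is closed in $(x,y,v)$. So
$$\rho(x,y):=\sup_{k\ge0}\nu(F_k(x,y))$$
is a Borel function. It has the following properties.

- **(R1)** $\rho$ is a pseudometric, and $\rho(Px,Py)\le\rho(x,y)$.
- **(R2)** If $w$ separates $x$ and $y$, then $\rho(x,w)\le\rho(x,y)$ and $\rho(w,y)\le\rho(x,y)$.
- **(R3)** For typical $x<y$ in $\Lambda$, we have $\rho(x,y)\ge\nu\{v:x<v<y\}>0$.

For (R1), note that $F_k(x,x)$ is null, that $F_k(x,z)\subset F_k(x,y)\cup F_k(y,z)$, and that $F_k(Px,Py)\subset F_{k+1}(x,y)$. For (R2), every continuum $C$ containing $x$ and $y$ meets $M(w)$. So $C\cup M(w)$ is a continuum containing $w$, and $P^kM(w)$ meets $M(v)$ only for a null set of $v$. Property (R3) follows from $k=0$ and Lemma 3.

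*Step 2: small sets.* We claim that for each $\varepsilon>0$ there are typical $x<y$ in $\Lambda$ with $\rho(x,y)\le\varepsilon$. Suppose not. The order is linear up to a null set of pairs, so $\nu\{v':v'<v\}$ is uniformly distributed as $v$ ranges over $\Lambda$. We can thus choose typical points $v_1<\dots<v_s$ that divide $\Lambda$ into order intervals of measure at most $\varepsilon/10$.

Let $\mathcal F$ consist of the continua that meet $M(v_i)$ and $M(v_{i+1})$ for some $i$. For each $i$, fix $k$ with $\nu(F_k(v_i,v_{i+1}))>\varepsilon$. This set meets at least ten of the intervals in positive measure. So, for some $j$, it contains typical points $v<v_j$ and $v'>v_{j+3}$ that are asymptotic neither to $P^kv_i$ nor to $P^kv_{i+1}$.

Let $C$ be a continuum meeting $M(v_i)$ and $M(v_{i+1})$. Apply the definition of $F_k$ to $C\cup M(v_i)\cup M(v_{i+1})$. It shows that $P^kC$ meets both $M(v)\subset L(v_j)$ and $M(v')\subset R(v_{j+3})$.

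A continuum that meets $L(x)$ and $R(y)$ contains a continuum in $Z(x,y)$ joining $M(x)$ to $M(y)$. Indeed, otherwise its intersection with the slab would split into two disjoint compact sets, one missing $M(x)$ and the other missing $M(y)$, and this would disconnect it. So $P^kC$ contains two members of $\mathcal F$, lying in the disjoint slabs $Z(v_j,v_{j+1})$ and $Z(v_{j+2},v_{j+3})$. Lemma 2 gives $h(P)>0$, which proves the claim.

By (R2) and (R3), there are thus sets of positive measure with arbitrarily small $\rho$-diameter.

*Step 3: convex subgroups.* The function $u\mapsto\rho(u,P^ju)$ does not increase along orbits, so it equals a constant $\bar\rho(j)$ almost everywhere. Fix a typical $x_0\in\Lambda$ and put $x_j:=P^jx_0$ for $j\in\mathbb Z$. We may assume that $\rho(x_i,x_j)=\bar\rho(j-i)$ for all $i,j$.

Say that $l$ *separates* $i$ and $j$ if $x_l$ separates $x_i$ and $x_j$. Call a subgroup of $\mathbb Z$ *convex* if every integer that separates two elements of a coset belongs to that coset. This is an invariant measurable property of the orbit, so it does not depend on the typical point $x_0$.

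Let $E_\varepsilon:=\{j:\bar\rho(j)<\varepsilon\}$. If $U$ has positive measure and $\rho$-diameter below $\varepsilon$, then $E_\varepsilon$ contains every $j$ with $\nu(U\cap P^{-j}U)>0$. So $E_\varepsilon$ has bounded gaps, by Khintchine's recurrence theorem.

Let $G_\varepsilon$ be the subgroup generated by the symmetric set $E_\varepsilon$. For $j\in G_\varepsilon$, let $|j|_\varepsilon$ be the least number of elements of $E_\varepsilon$ with sum $j$. Since $E_\varepsilon$ has bounded gaps, this length has a finite maximum $D\ge1$.

Suppose that $l$ separates $i$ and $j$, where $j-i\in G_\varepsilon$. Take a shortest chain from $i$ to $j$ with steps in $E_\varepsilon$. Either $l$ is on the chain, or it separates two consecutive members. In the second case, it is one step from each of them by (R2). In both cases,
$$l-i\in G_\varepsilon,\qquad|j-i|_\varepsilon\ge|l-i|_\varepsilon+|j-l|_\varepsilon-1.\tag{9}$$
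In particular, $G_\varepsilon$ is convex.

Now choose $p$ with $|p-l|_\varepsilon=D$. Then $l$ separates $p$ from one of $i$ and $j$, say from $i$. Applying (9) to this pair gives $D\ge|l-i|_\varepsilon+D-1$. We conclude that
$$l\text{ separates }i,j\text{ and }j-i\in G_\varepsilon\quad\Longrightarrow\quad\min\{\bar\rho(l-i),\bar\rho(j-l)\}<\varepsilon.\tag{10}$$

*Step 4: recurrence along the subgroups.* Let $V$ be an open neighborhood of $M(x_0)$. By Lemmas 3 and 5, there are orbit points $x_{k'}<x_k<x_0<x_l<x_{l'}$ in $\Lambda$ with $Z(x_{k'},x_{l'})\subset V$. By (R3), we can take $\varepsilon$ smaller than the $\rho$-distances between consecutive ones.

Suppose that $j\in G_\varepsilon$ and $x_j\in R(x_{l'})$. Then $l$ separates $0$ and $j$, and $l'$ separates $l$ and $j$. So $\bar\rho(l)>\varepsilon$ and $\bar\rho(j-l)\ge\bar\rho(l'-l)>\varepsilon$, contrary to (10). Similarly $x_j\notin L(x_{k'})$. Thus $x_j\in V$ for all $j\in G_\varepsilon$.

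Since $V$ was arbitrary, for every $m\ge0$,
$$\limsup_{\varepsilon\to0}\ \sup_{j\in G_\varepsilon}|x_{m+j}-x_m|\le\operatorname{diam}P^mM(x_0).$$
By Egorov's theorem, the right side tends to zero uniformly for $x_0$ in a subset of $\Lambda$ of positive measure. Almost every backward orbit visits this subset infinitely often. Hence
$$\lim_{\varepsilon\to0}\ \sup_{j\in G_\varepsilon}|P^ja-a|=0\quad\text{for almost every }a.\tag{11}$$

As $\nu$ has no atoms, the index of $G_\varepsilon$ tends to infinity. Refine the chain $(G_{1/m})$ to a strictly decreasing chain of convex subgroups $q_m\mathbb Z$, with no convex subgroup strictly between consecutive ones. It remains to show that $q_{m+1}=2q_m$ for all large $m$.

*Step 5: consecutive subgroups.* Let $G\supset G'$ be consecutive members of the chain. We prove the following statement.

> **(S)** If $i,l,j$ are congruent modulo $G$ and pairwise incongruent modulo $G'$, then $l$ does not separate $i$ and $j$.

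Call a pair $(i,j)$ with $j-i\in G\setminus G'$ *split* if it is separated by some $l$ that is incongruent to both modulo $G'$. By convexity, such an $l$ lies in $i+G$ and separates the entire coset $i+G'$ from $j+G'$. So being split depends only on the two cosets.

Suppose first that for each $d\in G\setminus G'$, some pair $(k,k+d)$ is split. There are finitely many split pairs of cosets. For each of them, fix a separating integer $l$. By recurrence and Lemma 5, there is a second separating integer $l'\in l+G'$ with $x_{l'}$ in the block of $x_l$. Name them so that $x_l<x_{l'}$.

Let $\mathcal F$ consist of the continua that meet $M(x_i)$ and $M(x_j)$ for some $i,j$ with $j-i\in G\setminus G'$. For such a continuum $C$, the pair $(i+k,j+k)$ is split for some $0\le k<[\mathbb Z:G']$. Exchanging $i$ and $j$ if necessary, we have $M(x_{i+k})\subset L(x_l)$ and $M(x_{j+k})\subset R(x_{l'})$.

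So $P^kC$ contains a continuum in $\Omega\setminus R(x_l)$ joining $M(x_{i+k})$ to $M(x_l)$. It also contains one in $\Omega\setminus L(x_{l'})$ joining $M(x_{l'})$ to $M(x_{j+k})$. Both belong to $\mathcal F$, and they lie in disjoint compact sets taken from a finite list. By Lemma 2, $h(P)>0$, a contradiction.

Hence there is $d\in G\setminus G'$ such that no pair $(k,k+d)$ is split. Put $G'':=G'+d\mathbb Z$. Let $l$ separate two elements $i,j$ of a coset of $G''$. We claim that $l$ is congruent to $i$ or to $j$ modulo $G'$.

Suppose not. Adding $d$ arranges the cosets of $G'$ inside $i+G''$ in a cycle. Removing the coset of $l$, if it is present, leaves a path from the coset of $i$ to that of $j$. Each coset on this path lies in one side of $x_l$. So $l$ separates two consecutive ones, and a pair $(k,k+d)$ is split. This proves the claim. The claim shows that $G''$ is convex, so $G''=G$. It is then exactly (S).

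*Step 6: conclusion.* Let $\mathcal I_m$ be the $\sigma$-algebra of $P^{q_m}$-invariant sets. By (11) and the ergodic theorem, $\mathbb E(\phi\mid\mathcal I_m)\to\phi$ almost everywhere for each continuous $\phi$. So the increasing algebras $\mathcal I_m$ generate all measurable sets, up to null sets. By the martingale theorem, $\mathbb E(1_\Lambda\mid\mathcal I_m)(x_0)\to1$ for typical $x_0\in\Lambda$.

Thus, for large $m$, the indices $j\in q_m\mathbb Z$ with $x_j\in\Lambda$ have relative frequency above $2/3$. If $q_{m+1}/q_m\ge3$, such indices occur in three different cosets of $q_{m+1}\mathbb Z$. The three corresponding points of $\Lambda$ are ordered, and the middle one separates the other two. This contradicts (S). Hence $q_{m+1}=2q_m$ for large $m$, and (11) gives (5).

Finally, $P$ permutes the atoms of $\mathcal I_m$ cyclically, and their number divides $q_m$. Since these algebras generate and $\nu$ has no atoms, $(P,\nu)$ is isomorphic to an adding machine of the stated form. ∎

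## 4. Applications

### 4.1 A criterion for entrainment

Theorem 1 reduces global entrainment to a question about periodic solutions alone.

**Corollary 1.** Under Assumption 1, the following statements are equivalent.

(a) There is an asymptotically stable $T$-periodic solution that attracts every solution starting in $\Omega$.

(b) There is only one periodic solution starting in $\Omega$.

(c) Every periodic solution starting in $\Omega$ is locally asymptotically stable.

In particular, (a) holds if no periodic solution has a real Floquet multiplier of modulus at least one.

*Proof.* Clearly (a) implies (c). Assume (c). For each $N$, every fixed point of $P^N$ is isolated and has index $1$. Since $P^N(\Omega)\subset\operatorname{int}\Omega$, the indices sum to $1$. So each $P^N$ has exactly one fixed point, which gives (b).

Assume (b), and let $p$ be the periodic point. It is fixed, and its index for $P^2$ is $1$. By (2), at most one eigenvalue of $DP(p)$, counted with multiplicity, has modulus at least one. Such an eigenvalue is real. If its modulus exceeded one, the index for $P^2$ would be $-1$.

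If its modulus equals one, we use the center manifold reduction (Kuznetsov, 2004, Chapter 5). Near $p$, the map $P^2$ is conjugate to the product of a linear contraction and an increasing interval map with an isolated fixed point. The index is $1$ only if this point attracts from both sides. In all cases, $p$ is asymptotically stable.

The complement of its basin in $\Omega$ is compact and forward invariant. If it were nonempty, it would carry an ergodic measure, contrary to Theorem 1(a). This proves (a). For the last statement, (2) shows that every non-real multiplier has modulus below one. ∎

Thus, however large the input, entrainment can fail only if a second periodic solution is present. When there are several periodic solutions, we have the following result.

**Corollary 2.** Under Assumption 1, suppose that the periodic solutions have bounded orders. Let $\Pi$ be the set of periodic points of $P$. Then for every $a\in\Omega$,
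$$\lim_{N\to\infty}\frac1N\sum_{j=0}^{N-1}\operatorname{dist}(x(jT,a),\Pi)=0.$$

*Proof.* The set $\Pi$ is closed. By Theorem 1(a) and ergodic decomposition, it carries every invariant measure. In particular, it carries every limit of the empirical distributions of the orbit of $a$. ∎

### 4.2 The seasonally forced SEIR model

Consider
$$\begin{aligned}\dot x_1&=\zeta-\beta(t)x_1x_3-\zeta x_1,\\ \dot x_2&=\beta(t)x_1x_3-(k_1+\zeta)x_2,\\ \dot x_3&=k_1x_2-(k_2+\zeta)x_3\end{aligned}\tag{12}$$
on the open positive orthant $X$. Here $\zeta,k_1,k_2>0$, and the contact rate $\beta$ is continuous, positive and $T$-periodic. Period doubling in this model was observed numerically by Aron and Schwartz (1984).

We assume *uniform persistence*: every solution eventually remains in one fixed compact subset of $X$. See Nakata and Kuniya (2010) for threshold conditions in periodic models of this type.

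**Proposition 2.** If (12) is uniformly persistent, then the conclusions of Theorem 1 and of Corollaries 1 and 2 hold on $X$, whatever the size and shape of $\beta$.

*Proof.* Uniform persistence gives a compact attractor that attracts all compact subsets of $X$ (Hale, 1988). By Remark 1, it suffices to verify (2) on compact subsets. We use the norm of Li and Muldowney (1995a), whose estimate is pointwise in time. The second compound equation is
$$\dot z=\begin{bmatrix}-\beta x_3-k_1-2\zeta&\beta x_1&\beta x_1\\ k_1&-\beta x_3-k_2-2\zeta&0\\ 0&\beta x_3&-k_1-k_2-2\zeta\end{bmatrix}z.$$
Let $V:=\max\{|z_1|,\ (x_2/x_3)(|z_2|+|z_3|)\}$. The upper derivatives of the two terms are at most $g_1V$ and $g_2V$, respectively, whenever they attain the maximum. Here, by (12),
$$g_1=-\beta x_3-k_1-2\zeta+\frac{\beta x_1x_3}{x_2}\le\frac{\dot x_2}{x_2}-\zeta,\qquad g_2=\frac{\dot x_2}{x_2}-\frac{\dot x_3}{x_3}+\frac{k_1x_2}{x_3}-k_2-2\zeta=\frac{\dot x_2}{x_2}-\zeta.$$
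So $V(t)\le e^{-\zeta t}V(0)\,x_2(t)/x_2(0)$. Solutions starting in a compact subset of $X$ remain in a compact subset of $X$, and (2) follows. ∎

In particular, a persistent epidemic with only one positive periodic solution always settles into that seasonal cycle. If the epidemic is not chaotic, each of its ergodic steady states is periodic or of period-doubling type.

## 5. Conclusion

A periodically forced 2-contractive system behaves in several respects like a one-dimensional map, whatever its dimension. Its typical stable manifolds separate the state space, and periodic solutions accumulate on all its steady states. Without a horseshoe, its only aperiodic steady states are of period-doubling type.

Theorem 1 is a statement about invariant measures, and Corollary 2 gives convergence only on average. We do not know whether, for $n\ge3$, a bound on the orders of the periodic solutions forces every solution to converge to one of them. It would also be interesting to extend the results to periodic delay equations and parabolic equations.

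## Appendix

*Proof of Lemma 1.* By (2), there is $N$ such that the singular values of $DP^N(a)$ satisfy $\sigma_1\sigma_2\le1/100$ for all $a\in\Omega$. In particular, $\sigma_2\le1/10$. Given $\gamma>0$, choose $d_0>0$ such that
$$|P^Nb-P^Na-DP^N(a)(b-a)|\le\gamma|b-a|$$
whenever $a,b\in\Omega$ and $|b-a|\le d_0$.

Let $U\subset\Omega$ have diameter at most $d\le d_0$. Pick $a\in U$ and put $s:=\sigma_2+\gamma$. Then $P^NU$ lies within distance $sd$ of a segment of length $2\sigma_1d$. Cut this segment into pieces of length at most $sd$. This shows that $P^NU$ is a union of at most $2\sigma_1/s+1$ subsets of $\Omega$, each of diameter at most $3sd$.

Since $\sigma_1$ is bounded on $\Omega$, we can fix $\gamma$ so small that, for all $a$,
$$3s\le1,\qquad(2\sigma_1/s+1)(3s)^2=9(2\sigma_1s+s^2)\le1/2.$$
Start from a finite cover of $\Omega$ by subsets of diameter at most $d_0$. Each application of $P^N$ halves the sum of the squared diameter bounds and keeps these bounds at most $d_0$. Since $P^m(\Omega)\subset P^{N\lfloor m/N\rfloor}(\Omega)$, the lemma follows with $\kappa=(\log2)/N$. ∎
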